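\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\Lam}{\Lambda}
\newcommand{\cLam}{\widetilde{\Lambda}}
\newcommand{\cSig}{\widetilde{\Sigma}}
\newcommand{\cM}{\widetilde{M}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[A counting proof of finiteness for pseudo-Anosov flows]{A counting proof of finiteness for pseudo-Anosov flows on hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
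We give a short proof of the theorem of Gabai and Li that a closed hyperbolic 3-manifold supports finitely many orbit equivalence classes of Anosov and pseudo-Anosov flows. Only the stable lamination is put in a standard position, and the main step is a count of disjoint intervals.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we give a new proof of the following theorem of Gabai--Li \cite{GL}.

\begin{theorem}\label{thm:main}
The Anosov and pseudo-Anosov flows on a closed hyperbolic 3-manifold $M$ fall into finitely many orbit equivalence classes.
\end{theorem}

The flows may be merely topological, and nothing is assumed about the orientability of $M$ or of the foliations.

The finiteness conjecture predicts the same conclusion for transitive flows on every closed 3-manifold. An early case is Ghys's classification of Anosov flows on circle bundles \cite{Ghys}. Much of the recent progress rests on work of Barthelm\'e--Mann \cite{BM} and Barthelm\'e--Frankel--Mann \cite{BFM}, who recover a flow from the free homotopy classes of its closed orbits. Combined with contact geometry, this gave finiteness for Reeb Anosov flows \cite{BM} and, in work of Barthelm\'e--Tsang--Zung \cite{BTZ}, for flows without perfect fits. Bowden--Colin \cite{BC} use the finiteness of tight contact structures to prove Theorem \ref{thm:main} for Anosov flows, and for pseudo-Anosov flows whose singular orbits have atoroidal complement. Landry--Taylor \cite{LT} treat the flows almost transverse to a given finite depth foliation.

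\subsection*{Relationship to other works}
The closest work is \cite{GL}, which contains the only other proof of the full theorem that we know. We begin and end as it does: Gabai's theorem \cite{Gabai} supplies finitely many branched surfaces, and \cite{BFM} reduces the problem to free homotopy classes. We also take two ideas from it. The flow direction makes an Euler class vanish, and a closed orbit is detected by an interval of leaves that is mapped into itself.

Between these two ends, Gabai--Li normalize the stable and unstable laminations simultaneously, exclude a common limit lamination, and then cut and split until the two branched surfaces are transverse. They also need Li's finiteness theorem for singular orbits \cite{Li} and a separate reduction for Anosov flows. None of these steps is needed here, and we use no result proved in \cite{GL} or \cite{Li}.

Our main step, Proposition \ref{prop:approach}, is in the spirit of the leaf pocket theorem of Thurston and Calegari--Dunfield \cite{CD}, but its constants depend only on a branched surface. Its proof adapts Plante's growth argument \cite{Plante} and the complexity argument of Morse--Hedlund \cite{MH}. Section \ref{sec:leaves} consists of known techniques, which are credited there.

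\subsection*{Idea of the Proof}
By Gabai's theorem, we may fix a branched surface $\Sigma$ carrying no sphere or torus, and consider the flows whose stable laminations it fully carries. In Section \ref{sec:closed}, we show that $\Sigma$ carries no closed surface at all. This gives a linear isoperimetric inequality. In Section \ref{sec:leaves}, we deduce that every lifted stable leaf is uniformly quasi-isometric to the upper half-plane, with the flow lines running up to $\infty$.

In Section \ref{sec:parallel}, we show that two leaves which run over the same triangles of $\Sigma$ on a ball of a fixed radius come arbitrarily close to each other, and do so inside prescribed half-planes. The reason is that the transverse interval between them has exponentially many disjoint holonomy images, so some of these are short. Where two stable leaves are close, an unstable leaf crosses both.

In Section \ref{sec:patterns}, we record which triangulated balls of a fixed radius occur in the stable leaves, and roughly how they sit in the upper half-plane. There are finitely many possible records. If $\phi$ and $\psi$ have the same record, then we can follow a closed orbit of $\phi$ by a chain of stable leaves of $\psi$. The unstable leaves joining consecutive members of the chain produce an interval of leaves mapped into itself, and hence a closed orbit of $\psi$.

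Hyperbolicity of $M$ enters only through transitivity of the flows and Theorems \ref{thm:BFM} and \ref{thm:Gabai}.

\section{Preliminaries}\label{sec:prelim}

We use the topological definition of pseudo-Anosov flow in \cite[Chapter 1]{BMbook}, which includes Anosov flows. Throughout, $M$ is a closed hyperbolic 3-manifold and $G=\pi_1(M)$. Every pseudo-Anosov flow on $M$ is transitive \cite[Proposition 2.7]{Mosher}, so its stable leaves are dense.

\subsection{The orbit space}
The flow lines of $\phi$ in $\cM$ form a plane $\Orb_\phi$, and $\cM\to\Orb_\phi$ is a trivial $\R$-bundle \cite{FM,BMbook}. The stable and unstable foliations project to $G$-invariant singular foliations of $\Orb_\phi$. A \emph{stable line} is a regular stable leaf in $\Orb_\phi$, or the union of two adjacent prongs of a singular one. We use two standard facts.
\begin{itemize}
\item[(O1)] An unstable leaf meets a stable line $\ell$ at most once. If it does meet $\ell$, it separates the two resulting halves of $\ell$ from each other in $\Orb_\phi$.
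\item[(O2)] An element of $G$ that preserves a leaf fixes a point of that leaf.
\end{itemize}
Let $\Per(\phi)\subset G$ be the set of elements that fix a point of $\Orb_\phi$.

\begin{theorem}[Barthelm\'e--Frankel--Mann \cite{BFM}, Theorem 1.1 and Proposition 1.2]\label{thm:BFM}
If $\phi,\psi$ are pseudo-Anosov flows on a closed hyperbolic 3-manifold and $\Per(\phi)=\Per(\psi)$, then $\phi$ and $\psi$ are orbit equivalent.
\end{theorem}

Here an orbit equivalence may reverse the direction of the flow. Forbidding this at most doubles the number of classes.

\begin{lemma}\label{lem:roots}
If $g^k\in\Per(\phi)$ for some $k\neq0$, then $g\in\Per(\phi)$.
\end{lemma}

\begin{proof}
We may assume $g\ne1$, so that $h=g^k\neq1$. The fixed points of $h$ are the vertices of a tree whose edges are the lozenges joining them, and $h$ translates the flow lines at the two ends of an edge in opposite directions; see \cite[Theorem 4.8]{Fenley} and \cite[Section 2]{BF}. The element $g$ acts on this tree with finite order, so it fixes a vertex or inverts an edge. It cannot invert an edge, because it commutes with $h$ and preserves the direction of the flow.
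\end{proof}

From now until the final proof of Section \ref{sec:patterns}, we assume that $M$ is orientable.

\subsection{The stable lamination}
Split the stable foliation open along its singular leaves. If there are none, split it along one leaf that is a plane. The result is a nowhere dense essential lamination $\Lam=\Lam_\phi$ without isolated leaves; see \cite{GO} and \cite[Chapter 6]{Calegari}. The flow lifts to a flow $\phi_t$ along the leaves of $\Lam$ and of its preimage $\cLam\subset\cM$. There is an equivariant projection $\Theta:\cLam\to\Orb_\phi$.

Write $z^+$ for the forward flow ray from $z\in\cLam$, and $d$ for distance along leaves, in any continuous leafwise path metric lifted from $\Lam$. We use the following standard properties.
\begin{itemize}
\item[(L1)] Each leaf $L$ of $\cLam$ is a properly embedded plane, and $\Theta$ identifies its space of flow lines with a stable line $\ell(L)$. Each point of $\Orb_\phi$ lies on $\ell(L)$ for a finite, nonzero number of leaves $L$.
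\item[(L2)] The completed complementary regions of $\Lam$ are finitely many bundles over the circle whose fibers are ideal polygons with at least three sides, or else a single copy of $\R^2\times I$. Each boundary leaf is a plane, or an annulus with a closed orbit as its core.
\item[(L3)] The distance $d(z,\phi_tz)$ is bounded when $t$ is bounded and tends to infinity with $|t|$, uniformly in $z$.
\item[(L4)] For all $s,\epsilon>0$ there is $T>0$ such that $d(z,z')\le s$ implies $d(\phi_tz,z'^+)\le\epsilon$ for all $t\geq T$.
\item[(L5)] If $z,z'\in\cLam$ are sufficiently close in $\cM$, then the leaf of $z'$ contains a point $z''$ with $d(z',z'')\le1$ such that $\Theta(z)$ and $\Theta(z'')$ lie on one unstable leaf.
\end{itemize}
The first two describe the construction. The last three follow by compactness of $\Lam$ from, respectively, the triviality of $\cM\to\Orb_\phi$, the forward convergence of orbits along stable leaves, and the existence of flow boxes. The constants in them depend on $\phi$. All five properties persist when we isotope $\Lam$ and transport $\phi_t$ and $\Theta$ with it.

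\subsection{Branched surfaces and tiles}

\begin{theorem}[Gabai \cite{Gabai}, Theorem 6.5]\label{thm:Gabai}
A closed orientable hyperbolic 3-manifold contains finitely many branched surfaces, none of which carries a sphere or a torus, such that every nowhere dense essential lamination is, after an isotopy, fully carried by one of them.
\end{theorem}

\begin{remark}
Gabai states this for essential branched surfaces. Of essentiality we retain only the consequence, also used in \cite{GL}, that in a hyperbolic manifold no sphere or torus is carried; see \cite{GO} and \cite[Section 4]{AL}. To pass from ``carried'' to ``fully carried'', add all sub-branched surfaces to the list.
\end{remark}

Fix one of these branched surfaces $\Sigma$ that fully carries some $\Lam_\phi$, with generic branch locus. Let $\pi:N(\Sigma)\to\Sigma$ be its fibered neighborhood and $\cSig$ its preimage in $\cM$. We call $\phi$ a \emph{$\Sigma$-flow} if $\Lam_\phi$ has been isotoped to be fully carried by $\Sigma$. As usual, we arrange that $\partial_hN(\Sigma)\subset\Lam_\phi$. Below, $\Lam$ is always the lamination of a $\Sigma$-flow, and a constant is \emph{uniform} if it is independent of the $\Sigma$-flow and of the leaf.

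Triangulate $\Sigma$ with the branch locus in the 1-skeleton. After a barycentric subdivision, we can color the edges with three colors so that every triangle has one edge of each color. An edge $e$ has two sides. Let $e^+$ and $e^-$ be the sets of triangles adjacent to $e$ on these sides; each has one or two elements. A \emph{weight} is a function $w$ from the triangles to $[0,\infty)$. Put
\[
\|w\|=\sum_\sigma w(\sigma),\qquad w(e^\pm)=\sum_{\sigma\in e^\pm}w(\sigma),\qquad \partial w(e)=w(e^+)-w(e^-).
\]
Every nonzero integral solution of the branch equations $\partial w=0$ is realized by an embedded closed surface carried by $\Sigma$.

The triangulation pulls back to the leaves of $\Lam$ and $\cLam$, where we call its triangles \emph{tiles}. We take $d$ to be the metric in which each tile is a unit equilateral triangle. For a tile $x$ and a color $a$, let $xa$ be the tile adjacent to $x$ across its edge of color $a$. This defines $xv$ for every word $v$ in the colors. We say that $xv$ is within $|v|$ \emph{steps} of $x$.

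\begin{definition}
The \emph{$k$-type} of a tile $x$ is the function that assigns to each word $v$ with $|v|\le k$ the triangle of $\Sigma$ under $xv$. Two tiles in $\cM$ are \emph{stacked} if they lie over the same triangle of $\cSig$.
\end{definition}

If $x,x'$ are stacked and have the same $k$-type, then $xv,x'v$ are stacked and have the same $(k-|v|)$-type whenever $|v|\le k$.

Let $X_\sigma$ be the set of tiles of $\Lam$ over a triangle $\sigma$. It is linearly ordered, up to reversal, by the $I$-fiber over the center of $\sigma$. The set $X_e$ of edges of $\Lam$ over an edge $e$ is ordered in the same way. The sets $X_\sigma$ with $\sigma\in e^+$ partition $X_e$ into at most two convex subsets, and so do those with $\sigma\in e^-$. By induction on $k$, it follows that \emph{the tiles of a given $k$-type form a convex subset of $X_\sigma$}.

\section{Carried Surfaces}\label{sec:closed}

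In this section, we prove the following result. The Euler class obstruction is applied in \cite{GL} near a limit lamination; we apply it on all of $N(\Sigma)$.

\begin{prop}\label{prop:noclosed}
The branched surface $\Sigma$ carries no closed surface.
\end{prop}

\begin{proof}
If $\Sigma$ carried a projective plane or a Klein bottle, it would carry the sphere or torus bounding a regular neighborhood. So every carried closed surface has $\chi<0$. The same holds for closed surfaces immersed in $\Sigma$, since $\chi$ depends only on the weights. The plane bundle $E=\pi^*T\Sigma$ restricts to the tangent bundle of any carried surface. It therefore suffices to find a nowhere zero section of $E$ over $N(\Sigma)$.

Give $\Sigma$ a Riemannian metric and pull it back to the leaves. For a small fixed $t>0$, the direction from $z$ to $\phi_tz$ defines a continuous unit section $V$ of $E$ over $\Lam$. We must extend $V$ across the \emph{gaps}, the closures of the components of the $I$-fibers minus $\Lam$. The gaps form an $I$-bundle $W$ over a surface $F$. This surface has finitely many components, and the length of a gap tends to zero as it leaves compact subsets of $F$.

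For a gap $[z,z']$, orient $E$ using the orientation of $M$ and the direction from $z$ to $z'$, and let $\theta$ be the angle from $V(z)$ to $V(z')$. This angle is unchanged when $z$ and $z'$ are exchanged. We obtain a continuous map $\theta:F\to\R/2\pi\Z$ that tends to $0$ at infinity.

\smallskip
\noindent\emph{Step 1: $\theta$ lifts to $\R$.}
It suffices to show that $\theta$ has degree zero on every simple closed curve $c_0$ in the interior of the double cover $\partial_hW$ of $F$. Such a curve lies in a boundary leaf, and the other ends of its gaps trace a simple closed curve $c_1$ in a boundary leaf, with the same projection to $\Sigma$. The degree is the difference of the winding numbers of $V$ along $c_0$ and $c_1$. Here a winding number is measured against the short secants of the curve, so it is invariant under isotopy of the curve in its leaf.

The curves $c_0,c_1$ are homotopic in $M$, and leaves are $\pi_1$-injective. If the curves are essential, then each is isotopic in its leaf to a closed orbit by (L2), and both winding numbers are $0$. Otherwise each bounds a disk in its leaf, and its winding number is $-1$ or $+1$ according as the disk lies to its left or its right. If the disks lay on opposite sides, they would fit together to give a sphere immersed in $\Sigma$. So the winding numbers again agree.

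\smallskip
\noindent\emph{Step 2: each component of $F$ has at most one end.}
Outside a compact set, $W$ coincides with the completed complement of $\Lam$. If that is $\R^2\times I$, there is only one end. Otherwise the ends are the cusps of the ideal polygon bundles, and a gap far out in a cusp joins the two sides of that cusp. Take a proper line in $F$, and lift the strip of gaps over it to the universal cover $(\text{ideal polygon})\times\R$ of its region. Each edge of the strip stays on one side of the polygon. Two distinct sides share at most one ideal vertex, so both ends of the line go out the same cusp.

\smallskip
By Steps 1 and 2, there is a lift $\tilde\theta:F\to\R$ that tends to $0$ at infinity. Extend $V$ across each gap by rotating it at constant speed through the angle $\tilde\theta$. Since $\tilde\theta\to0$ at infinity, the extension is continuous on $N(\Sigma)$.
\end{proof}

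\begin{corollary}\label{cor:C}
There is an integer $C\ge1$ such that $\|w\|\le C\max_e|\partial w(e)|$ for every weight $w$.
\end{corollary}

\begin{proof}
The branch equations have integer coefficients, so a nonzero weight solving them would yield a nonzero integral one, and hence a carried surface. Thus $\max_e|\partial w(e)|$ is positive on the compact simplex $\|w\|=1$.
\end{proof}

\section{Geometry of Stable Leaves}\label{sec:leaves}

In this section, we put upper half-plane coordinates on the leaves of $\cLam$. The equilateral tiles make each leaf a Riemann surface. The first lemma is a uniform version of a familiar consequence of Candel's theorem \cite{Candel}, and we prove it by Ahlfors's length--area method.

\begin{lemma}\label{lem:hyperbolic}
Every leaf $L$ of $\cLam$ is conformally a hyperbolic plane. There is a uniform $D\ge1$ such that every tile has hyperbolic diameter at most $D$, and every hyperbolic ball of radius $1$ meets at most $D$ tiles.
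\end{lemma}

\begin{proof}
A finite set of tiles in $L$ defines a weight $w$, and $|\partial w(e)|$ is at most the number of its boundary edges. Vertices have uniformly bounded valence. So Corollary \ref{cor:C} gives a uniform $C_1$ such that a Jordan domain with area $A$ and perimeter $l$, in the metric $d$, satisfies $A\le C_1(l+1)$. In particular, $A\le 2C_1l$ when $A\ge2C_1$.

Let $U:\{|\zeta|<r_0\}\to L$ be a uniformization, with $r_0\in\{1,\infty\}$. Let $A(r)$ and $l(r)$ be the area and perimeter of $U(\{|\zeta|<r\})$. By Cauchy--Schwarz, $l(r)^2\le2\pi rA'(r)$. Once $A(r)\ge2C_1$, we therefore have $(-1/A)'\ge1/(8\pi C_1^2r)$, and integration gives
\[
\frac1{A(r)}\ge\frac{\log(r_0/r)}{8\pi C_1^2}.
\]
Since $L$ has infinite area, it follows that $r_0=1$. It also follows that $A(1/2)$ is uniformly bounded, and then so is $l(r)$ for some $r\in(1/4,1/2)$. Hence $U(\{|\zeta|<1/4\})$ meets a uniformly bounded number of tiles. As $U(0)$ is arbitrary, the same holds for all hyperbolic unit balls.

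Finally, the open stars of vertices are conformal disks of finitely many isometry types. The Schwarz lemma, applied to their inclusions in $L$, uniformly bounds the hyperbolic diameters of tiles.
\end{proof}

Thus a tile within $k$ steps of $x$ lies within hyperbolic distance $D(k+1)$ of the center of $x$. Conversely, tiles containing points at hyperbolic distance $s$ are within $D(s+1)$ steps of each other. In particular, $d$ is quasi-isometric to the hyperbolic metric.

The next lemma is the quasigeodesic fan property, which is well known for Anosov flows; see \cite{BFP}. We include a proof that covers singular and topological flows, using the ``guessing geodesics'' argument of Masur--Schleimer and Bowditch \cite{MS,Bowditch}. Let $\HH$ be the upper half-plane.

\begin{lemma}\label{lem:fan}
All flow lines in a leaf $L$ of $\cLam$ converge in forward time to one point $\xi_L\in\partial L$. If $f:L\to\HH$ is a hyperbolic isometry with $f(\xi_L)=\infty$, then taking backward endpoints defines a homeomorphism $e_f:\ell(L)\to\R$, and for some $\kappa$,
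\begin{equation}\label{eq:fan}
|\operatorname{Re}f(z)-e_f(\Theta(z))|\le\kappa\operatorname{Im}f(z)\qquad\text{for all }z\in L.
\end{equation}
\end{lemma}

We call such an $f$ a \emph{chart}. The constant $\kappa$ need not be uniform, since we will use \eqref{eq:fan} only as $\operatorname{Im}f(z)\to0$.

\begin{proof}
We first work in the metric $d$. Take $T$ from (L4) with $s=2$ and $\epsilon=1$. Take $h$ so that points move at most $h-1$ in time at most $T$. We claim that if a path $c$ of length at most $2^k$ joins $x$ to $y$, and $z\in x^+$ satisfies $d(z,c)\ge(k+1)h$, then $d(z,y^+)\le1$.

Note that $z_0=\phi_{-T}z$ lies on $x^+$. For $k=0$ the claim follows from (L4). For $k>0$, let $m$ be the midpoint of $c$. Since $d(z_0,c)\ge kh+1$, induction gives $z_1\in m^+$ within $1$ of $z_0$, and then $z_2\in y^+$ within $1$ of $z_1$. Applying (L4) to $z_0,z_2$ proves the claim.

Now let $z$ lie on a flow segment from $x$ to $y$. If $d(z,y^+)\le1$, then $d(z,y)$ is bounded by (L3). So there is a constant $h'$ such that every path $c$ joining the ends of a flow segment satisfies
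\begin{equation}\label{eq:log}
d(z,c)\le h\log_2(1+\operatorname{length}c)+h'
\end{equation}
for all $z$ on the segment. Let $\gamma$ be a $d$-geodesic from $x$ to $y$, and choose $z$ on the segment to maximize $\Delta=d(z,\gamma)$. Follow the segment from $z$ in each direction until reaching an endpoint or a point at distance $2\Delta$ from $z$. Join the two points reached to $\gamma$ by shortest paths, and join the feet of these paths along $\gamma$. The resulting path has length at most $8\Delta$ and stays at distance at least $\Delta$ from $z$. Thus \eqref{eq:log} bounds $\Delta$.

By the Morse lemma, every flow segment lies within a fixed distance of the hyperbolic geodesic joining its ends. Flow lines are proper, so on passing to a limit, every flow line lies within a fixed Hausdorff distance of a complete hyperbolic geodesic, and its two ends converge to the two ends of that geodesic. By (L4) the forward endpoints all agree. This defines $\xi_L$ and $e_f$, and proves \eqref{eq:fan}.

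Two flow lines with the same backward endpoint are at finite Hausdorff distance. By (L4), applied far in the past, they are within $\epsilon$ of each other for every $\epsilon$, so they coincide. Hence $e_f$ is injective. Applying \eqref{eq:fan} at points of small imaginary part shows that $e_f$ is continuous and has dense image. So it is a homeomorphism.
\end{proof}

\section{Parallel Leaves}\label{sec:parallel}

In this section, we prove that leaves which are parallel on a ball of fixed size approach each other.

\begin{prop}\label{prop:approach}
There is a uniform $\rho$ with the following property. Let $L,L'$ be leaves of $\cLam$, and let $y\subset L$ and $y'\subset L'$ be stacked tiles with the same $2C$-type. Let $H\subset L$ and $H'\subset L'$ be open hyperbolic half-planes that contain the hyperbolic $\rho$-balls about the centers of $y$ and $y'$, respectively. Then there are points $z_n\in H$ and $z_n'\in H'$, leaving every compact subset of $L$ and of $L'$, whose distance in $\cM$ tends to zero.
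\end{prop}

We allow $L=L'$ and $y=y'$. The following lemma starts the count.

\begin{lemma}\label{lem:types}
For every tile $y$ and every $k\geq 0$, the set $Y_k$ of tiles within $k$ steps of $y$ contains at least $k+1$ different $k$-types.
\end{lemma}

\begin{proof}
Let $t_k$ be the number of $k$-types in $Y_k$, and let $\mathcal T$ be the set of $k$-types in $Y_{k+1}$. Then $t_k\le|\mathcal T|\le t_{k+1}$, and it suffices to rule out $t_k=t_{k+1}$. In that case every $\tau\in\mathcal T$ occurs in $Y_k$, and the $k$-type of a tile of $Y_{k+1}$ determines its $(k+1)$-type. So for each color $a$, the $k$-type of $xa$ is the same for all $x\in Y_{k+1}$ of type $\tau$. Call it $\tau a$. Choosing $x\in Y_k$ shows that $\tau a\in\mathcal T$ and $(\tau a)a=\tau$.

Let $w(\sigma)$ be the number of types in $\mathcal T$ lying over $\sigma$. If $e$ has color $a$, then $\tau\mapsto\tau a$ matches the types over $e^+$ with those over $e^-$. Hence $\partial w=0$, contradicting Corollary \ref{cor:C}.
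\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approach}]
Put $q=1+1/C$, and choose $\rho>D(C+1)$ so large that
\begin{equation}\label{eq:rho}
\sum_{k\,:\,D(k+2)\ge\rho}6D^2(k+2)\,q^{-k-1}<q^{-C}.
\end{equation}
Call a word $v$ \emph{admissible} if for every prefix $u$ of $v$, including $v$ itself, the tiles $yu$ and $y'u$ are stacked and are contained in $H$ and $H'$, respectively. In that case the images of $yv$ and $y'v$ in $M$ lie in one set $X_\sigma$. They span a closed interval $I(v)\subset X_\sigma$, possibly a single point.

Let $w_k(\sigma)$ be the largest number of pairwise disjoint intervals $I(v)\subset X_\sigma$ with $v$ admissible and $|v|\le k$. Then $w_k\le w_{k+1}$. We will show that $n_k=\|w_k\|$ tends to infinity.

\smallskip
\noindent\emph{Step 1: $n_C\ge C+1$.}
Every word $v$ with $|v|\le C$ is admissible, and $yv,y'v$ have the same $C$-type. By convexity, all tiles in $I(v)$ have that $C$-type. So different types give disjoint intervals, and Lemma \ref{lem:types} provides $C+1$ of them.

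\smallskip
\noindent\emph{Step 2: crossing an edge.}
Let $b_k$ be the number of tiles within $k+1$ steps of $y$ that meet the geodesic $\partial H$, plus the corresponding number for $y'$ and $\partial H'$. By Lemma \ref{lem:hyperbolic},
\begin{equation}\label{eq:b}
b_k\le6D^2(k+2),\qquad\text{and}\qquad b_k=0\ \text{ if }D(k+2)<\rho.
\end{equation}
Fix an edge $e$, of color $a$. Largest disjoint families over the triangles of $e^+$ give $w_k(e^+)$ disjoint intervals $I(v)$ in $X_e$. For one of these, the word $va$ can fail to be admissible in two ways.
\begin{itemize}
\item The tiles $yva$ and $y'va$ are not stacked. Then $I(v)$ meets both parts of the partition of $X_e$ given by $e^-$. This happens for at most one of the intervals.
\item The tile $yva$ meets $\partial H$, or $y'va$ meets $\partial H'$. Disjoint intervals have different tiles $yv$ and different tiles $y'v$, so this happens for at most $b_k$ of the intervals.
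\end{itemize}
For the remaining words, $I(va)$ and $I(v)$ are the same subset of $X_e$, so the intervals $I(va)$ are disjoint. Therefore $w_{k+1}(e^-)\ge w_k(e^+)-1-b_k$, and
\[
\partial w_k(e)\le w_{k+1}(e^-)-w_k(e^-)+1+b_k\le n_{k+1}-n_k+1+b_k.
\]
Exchanging the two sides of $e$ gives the same bound for $-\partial w_k(e)$.

\smallskip
\noindent\emph{Step 3: growth.}
Corollary \ref{cor:C} now gives $n_k\le C(n_{k+1}-n_k+1+b_k)$, that is,
\[
n_{k+1}-C\ge q(n_k-C)-b_k.
\]
Together with Step 1, this gives for $k\ge C$
\[
q^{-k}(n_k-C)\ge q^{-C}-\sum_{j\ge C}b_jq^{-j-1}.
\]
The right side is a positive constant by \eqref{eq:rho} and \eqref{eq:b}. Hence $n_k\to\infty$.

\smallskip
So some $X_\sigma$ contains arbitrarily large families of disjoint intervals $I(v)$. Fix $\epsilon>0$ and compact subsets of $L$ and $L'$. Only boundedly many members of such a family have length more than $\epsilon$ in the $I$-fiber over the center of $\sigma$. Since $L$ and $L'$ are properly embedded, each has finitely many tiles over any triangle of $\cSig$. So only boundedly many members have $yv$ or $y'v$ meeting the given compact sets. For any other member, the centers of $yv\subset H$ and $y'v\subset H'$ lie outside these sets and are within $\epsilon$ of each other in $\cM$.
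\end{proof}

\section{Patterns}\label{sec:patterns}

In this section, we show that a bounded amount of information about a $\Sigma$-flow $\phi$ determines $\Per(\phi)$, and we deduce Theorem \ref{thm:main}.

We first fix the scale. Consider the two hyperbolic half-planes
\[
\Omega_\pm=\{\zeta\in\HH:|\zeta\mp3|<1\}.
\]
Choose points $p_\pm$ such that $\Omega_\pm$ contains the hyperbolic ball of radius $\rho+D+1$ about $p_\pm$. By Lemma \ref{lem:hyperbolic}, there is a uniform integer $r$ such that, in any chart, a tile containing $p_+$ or $p_-$ is within $r$ steps of every tile that meets the segment $[i,100i]$. Put $R=r+2C$. Finally, fix a locally finite partition of $\HH$ into \emph{cells} of hyperbolic diameter at most $1$.

\begin{definition}[Pattern]
A \emph{frame} of a $\Sigma$-flow is a pair $(f,x)$, where $f:L\to\HH$ is a chart on a leaf of $\cLam$ and $x$ is a tile containing $f^{-1}(i)$. Its \emph{pattern} consists of the $R$-type of $x$ and, for each word $v$ with $|v|\le R$, the cell that contains the image under $f$ of the center of $xv$.
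\end{definition}

These centers lie within $D(R+1)$ of $i$. So \emph{the patterns of all frames of all $\Sigma$-flows form a finite set}. The group $G$ acts on frames by $g(f,x)=(f\circ g^{-1},gx)$, and this action preserves patterns.

\begin{prop}\label{prop:patterns}
Let $\phi$ and $\psi$ be $\Sigma$-flows. If every pattern of a frame of $\phi$ is also the pattern of a frame of $\psi$, then $\Per(\phi)\subset\Per(\psi)$.
\end{prop}

\begin{proof}
Let $g\in\Per(\phi)$ be nontrivial. By Lemma \ref{lem:roots}, we may replace $g$ by any nonzero power.

\smallskip
\noindent\emph{Step 1: a chain of frames.}
By (L1), we may assume that $g$ preserves a leaf $L$ of $\cLam_\phi$, its orientation, and a flow line in it. Then $g$ is a nontrivial isometry of $L$ fixing both ends of that flow line. So there is a chart $f$ on $L$ with $f\circ g=\lambda f$ for some positive $\lambda\neq1$. Passing to a power, we may assume $\lambda\ge10$. Write $\lambda=\mu^m$, with $m\ge1$ an integer and $10\le\mu\le100$.

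For $0\le j\le m$, put $f_j=\mu^{-j}f$, and choose tiles $x_j$ so that $(f_j,x_j)$ is a frame and $x_m=gx_0$. Then $(f_m,x_m)=g(f_0,x_0)$. For $j<m$, choose a frame $(f_j',x_j')$ of $\psi$ with the same pattern as $(f_j,x_j)$, and translate it by $G$ so that $x_j'$ is stacked with $x_j$. Put $(f_m',x_m')=g(f_0',x_0')$, which has the same two properties.

Let $L_j'$ be the domain of $f_j'$. Give the stable line $\ell_j=\ell(L_j')\subset\Orb_\psi$ the coordinate $e_{f_j'}$, and let $J_j\subset\ell_j$ be the segment $[-1,1]$ in this coordinate. Note that $J_m=gJ_0$.

\smallskip
\noindent\emph{Step 2: every unstable leaf that meets $J_j$ also meets $J_{j+1}$.}
Fix a sign, and let $x\subset L$ be a tile containing $f_j^{-1}(p_\pm)$. Since $i\in f_j(x_j)$ and $\mu i\in f_j(x_{j+1})$, we can write $x=x_jv=x_{j+1}v'$ with $|v|,|v'|\le r$. Put
\[
y=x_j'v\subset L_j',\qquad y'=x_{j+1}'v'\subset L_{j+1}'.
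\]
Because the patterns agree, both tiles are stacked with $x$ and have the same $2C$-type as $x$. Also, since $\mu f_{j+1}=f_j$, the centers of $f_j'(y)$ and $\mu f_{j+1}'(y')$ lie within $1$ of the center of $f_j(x)$, and so within $D+1$ of $p_\pm$. Thus Proposition \ref{prop:approach} applies to the tiles $y,y'$ of $\cLam_\psi$ and the half-planes
\[
H=(f_j')^{-1}(\Omega_\pm),\qquad H'=(\mu f_{j+1}')^{-1}(\Omega_\pm).
\]

Let $z_n,z_n'$ be the points it provides. For large $n$, (L5) gives $z_n''\in L_{j+1}'$ at bounded distance from $z_n'$ such that $\Theta(z_n)$ and $\Theta(z_n'')$ lie on one unstable leaf. The sequences $f_j'(z_n)$ and $\mu f_{j+1}'(z_n'')$ both approach the real interval $\pm[2,4]$. By \eqref{eq:fan}, for large $n$ this unstable leaf meets $\ell_j$ at a coordinate in $\pm(1,5)$, and meets $\ell_{j+1}$ at a coordinate in $\pm(1/\mu,5/\mu)$. Call it $u_\pm$.

So $u_-$ and $u_+$ meet $\ell_j$ on opposite sides of $J_j$, and both meet $J_{j+1}$. By (O1), an unstable leaf that meets $J_j$ separates $u_-$ from $u_+$. It must therefore meet $J_{j+1}$.

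\smallskip
\noindent\emph{Step 3: a fixed leaf.}
By Step 2, every unstable leaf that meets $J_0$ also meets $gJ_0$. Sliding along unstable leaves defines a map $J_0\to gJ_0$. By (O1), it is a monotone bijection onto the segment between the images of the endpoints, so it is continuous. Its composition with $g^{-1}$ maps $J_0$ to itself and has a fixed point. The unstable leaf through that point is preserved by $g$. By (O2), $g\in\Per(\psi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $M$ is orientable. By Theorem \ref{thm:Gabai}, every pseudo-Anosov flow is a $\Sigma$-flow for one of finitely many $\Sigma$. For each $\Sigma$ there are finitely many sets of patterns, and by Proposition \ref{prop:patterns} the set of patterns of $\phi$ determines $\Per(\phi)$. So there are finitely many possibilities for $\Per(\phi)$.

If $M$ is not orientable, let $\hat\phi$ be the lift of $\phi$ to the orientation double cover. It has the same orbit space as $\phi$, and Lemma \ref{lem:roots} gives $\Per(\phi)=\{g\in G:g^2\in\Per(\hat\phi)\}$. So again there are finitely many possibilities for $\Per(\phi)$.

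In both cases, Theorem \ref{thm:BFM} completes the proof.
\end{proof}

\subsection*{Tool use} This paper was written by an AI model.

\end{document}
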